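\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\om}{\omega}
\newcommand{\ho}{\hat\omega}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{On dimensions of cocompact hyperbolic reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every compact hyperbolic Coxeter polytope has dimension
at most $13$. Arithmeticity is not assumed. The previous bounds were
$29$ (Vinberg) and $17$ (Kolpakov), and examples are known up to
dimension $8$.

It follows that in dimensions at least $16$ all dihedral angles of a
hyperbolic Coxeter polytope of finite volume are $\pi/2$, $\pi/3$,
$\pi/4$ or $\pi/6$.
\end{abstract}

\section{Introduction}

Finiteness of the number of maximal arithmetic hyperbolic reflection
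groups rests on two bounds: one for the degree of the ground field, and
one for the dimension. An explicit bound for the degree in all
dimensions was obtained by Nikulin \cite{Nik3} and was lowered in
\cite{Nik4}, \cite{BL}. This paper is about the dimension, and about
all cocompact reflection groups, arithmetic or not.

Vinberg \cite{Vin1} proved that a compact Coxeter polytope in
$\mathbb H^n$ has $n\le 29$, and Bugaenko \cite{Bug} found an example
with $n=8$. Recently Guo and Zheng \cite{GZ} obtained $n\le 21$ for all
Coxeter polytopes of finite volume. Kolpakov \cite{Kol} obtained
$n\le 17$ for compact ones and $n\le 15$ for compact arithmetic ones.
Here we prove $n\le 13$ for all compact Coxeter polytopes. Dimensions
$9,\dots,13$ remain open.

Nikulin's narrow face \cite{Nik1}, \cite{Nik3} is the facet farthest
from an interior point. We use the farthest vertex, as Kolpakov does.
The interior point gives a tangent vector of length less than $1$ at
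this vertex, and one estimates from below its projections to the
components of the Coxeter diagram of the vertex. This scheme, and the
use of auxiliary points of the polytope, appear in \cite{Kol}. The
elementary estimates of Sections \ref{sec:gen} and \ref{sec:small} may
overlap with the local estimates on which \cite{Kol} relies. An
extremal vertex and the reduction to a few dimensions by Coxeter faces
are also used in \cite{GZ}.

The main difficulty is a long component $A_r$, $B_r$ or $D_r$. Its
edges have nearly the same direction, so their lengths say little. We
treat it by two methods. The first is a linear inequality for the
distances to the facets, which is strongest when two facets are nearly
parallel (Lemma \ref{wall}). The second leaves the extremal vertex
along a broken line which passes through one or two other vertices
(Lemmas \ref{path} and \ref{endB}).

No computer search is used. Each numerical assertion is the value of an
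explicit expression or the minimum of an explicit elementary function.
Decimal bounds are rounded in the safe direction.

\section{Compact Coxeter polytopes in dimensions $n\ge 14$}

Let $P\subset \mathbb H^n$ be a compact Coxeter polytope in the
hyperboloid model, where points have square $-1$. We identify a facet
with its outward unit normal and with a node of the Coxeter diagram.
For distinct facets, either $-(e,f)=\cos(\pi/m)$ or $-(e,f)>1$ (a dotted
edge). Thus
\begin{equation}
(e,f)=0\quad\text{or}\quad (e,f)\le -1/2. \label{gap}
\end{equation}
In the second case we say that $e$ and $f$ are \emph{joined}. An edge
with label $m=3$ is \emph{simple}, and one with label $m\ge4$ is
\emph{multiple}.

We use the following standard facts \cite{Vin2}. The polytope $P$ is
simple, and its faces correspond to the elliptic subdiagrams. There are
no parabolic subdiagrams. Every non-elliptic subdiagram contains a
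Lann\'er diagram. A Lann\'er diagram has at most five nodes. It is a
dotted edge, or a cycle with a multiple edge, or a tree with a label
$\ge5$.

We also need two known theorems.

\begin{theorem}[\cite{Bor}, {\cite[Theorem 2.2]{All}}]\label{face}
A face of a Coxeter polytope whose elliptic diagram has no component
$A_r$ or $D_5$ is itself a Coxeter polytope.
\end{theorem}

\begin{theorem}[{\cite[Theorem C]{Ale}}]\label{alex}
If $n\ge13$, the diagram of $P$ contains a Lann\'er diagram with at
least three nodes. In particular, it has a multiple edge.
\end{theorem}

Let $v$ be a vertex, and let $\Sigma=\{e_1,\dots,e_n\}$ be its diagram.
We often write $i$ for $e_i$. The edge of $P$ which leaves the facet
$e_i$ at $v$ has length $\ell_i$ and ends at a vertex $v_i$ on a new
facet $f_i$. The diagram of $v_i$ is
$\Sigma_i=(\Sigma\setminus i)\cup f_i$.

Fix an interior point of $P$, and let $v$ be a vertex at maximal
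distance from it. We call $v$ the \emph{farthest vertex}. Rescale the
interior point to a vector $o=v+u$ with $u\perp v$. Then $|u|<1$. For a
connected component $C$ of $\Sigma$, let $\mu(C)$ be the squared length
of the projection of $u$ to the span of $C$. We have
\begin{equation}
\sum_C\mu(C)=|u|^2<1. \label{budget}
\end{equation}
Nodes of $A_r$, $B_r$, $D_r$ are numbered as in the Appendix.

\begin{definition}
Let $i$ belong to a component $C$ with $r$ nodes. The facet $f=f_i$ and
the component $C$ are \emph{exceptional} in the following cases.

(1) $r=1$ and $\cosh^2\ell_i<3/2$.

(2) $r=2$, the facet $f$ is joined to no other component, and $C\cup f$
is the diagram of the triangle with angles $\pi/2,\pi/3,\pi/7$.

(3) $C$ is $A_r$, $B_r$ or $D_r$ with $r\ge5$, and the only edge from
$f$ to $\Sigma$ has label $5$ and goes to the node $1$ (for $A_r$, to
either end). We then call $f$ a \emph{tail}.
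\end{definition}

\begin{theorem}\label{tech}
Let $n=14$ or $15$, and let $C$ be a component with $r$ nodes at the
farthest vertex.

(a) There is at most one exceptional facet.

(b) If $r\le11$, then $\mu(C)\ge r/13$ for non-exceptional $C$, and
$\mu(C)\ge(r-1)/13$ for exceptional $C$.

(c) The case $r\ge12$ is impossible.
\end{theorem}

The proof occupies Section \ref{sec:proof}. It gives our main result.

\begin{theorem}\label{main}
A compact Coxeter polytope in $\mathbb H^n$ has $n\le13$. Equivalently,
$\mathbb H^n$ has no cocompact discrete reflection group for $n\ge14$.
\end{theorem}

\begin{proof}
If $n\ge16$, Theorems \ref{alex} and \ref{face} give a compact Coxeter
face of dimension $n-2$. So we may assume that $n=14$ or $15$. An
exceptional facet belongs to only one component (Lemma \ref{cross}(a)).
By Theorem \ref{tech}, $\sum\mu(C)\ge(n-1)/13\ge1$. This contradicts
\eqref{budget}.
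\end{proof}

\begin{corollary}
If $n\ge16$, every dihedral angle of a Coxeter polytope of finite volume
in $\mathbb H^n$ is $\pi/2$, $\pi/3$, $\pi/4$ or $\pi/6$.
\end{corollary}

\begin{proof}
No parabolic diagram has a label $5$ or a finite label $\ge7$. So a face
of codimension two with such a label has no ideal vertex. By Theorem
\ref{face} it is a compact Coxeter polytope, and $n-2\le13$.
\end{proof}

\section{Components of the diagram of the farthest vertex}\label{sec:proof}

This section contains the proof of Theorem \ref{tech}. The vertex $v$ is
the farthest one unless we say that it is arbitrary.

\subsection{General inequalities.}\label{sec:gen}

At an arbitrary vertex $v$, define $\om_i\perp v$ by
$(\om_i,e_k)=-\delta_{ik}$. Put $N_i=|\om_i|^2$ and
$\ho_i=\om_i/|\om_i|$. The $\ho_i$ are the directions of the edges. The
matrix $((\om_i,\om_k))$ is inverse to the Gram matrix of $\Sigma$. Its
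entries are non-negative, and they can only grow when an elliptic
diagram is enlarged. For $J\subset\Sigma$, let $F_J$ be the face spanned
at $v$ by the edges with numbers in $J$.

A facet $f\notin\Sigma$ has the form
$$
f=w+sv,\qquad w=\sum g_k\om_k,\qquad g_k=-(f,e_k)\ge0,\qquad
s=\sqrt{|w|^2-1}>0.
$$
We call $f$ \emph{strong at} $i$ if $g_i\ge\cos(\pi/5)$. Every Lann\'er
subdiagram of $\Sigma\cup f_i$ contains $f_i$ and $i$. Hence $f_i$ is
joined to the component of $i$, and at most four nodes have the same
$f_i$.

If $S\subset\Sigma$ and $S\cup f$ is elliptic, let $f^S$ be the
normalized projection of $f$ to $S^\perp$. It equals
$\sqrt{\nu(f,S)}\,f$ plus a non-negative combination of $S$, where
$\nu(f,S)$ is the number $N$ of the node $f$ in the diagram $S\cup f$.
For $f=f_i$ and $S=\Sigma\setminus i$ we write $\nu_i=\nu(f,S)$. In this
case $f^S=\cosh\ell_i\,\ho_i+\sinh\ell_i\,v$, so
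\begin{equation}
\sinh\ell_i=s\sqrt{\nu_i},\qquad
\cosh\ell_i=\gamma_i\sqrt{N_i\nu_i},\qquad
\gamma_i=\sum_k g_k\frac{(\om_k,\om_i)}{N_i}. \label{edge}
\end{equation}

A non-zero vector $q$ with $(q,e)\le0$ for all facets $e$ represents a
point of $P$. For a non-negative combination of facets and points of
$P$, it is enough to check this for the facets which occur in it.

At the farthest vertex put $x(q)=-(o,q)$, $x_i=x(e_i)$ and
$y_i=(u,\om_i)$. Then $x(f)=s-(w,u)>0$, $x_i>0$, $u=\sum x_i\om_i$, and
$x_i=\sum_k(e_i,e_k)y_k$. Let $u_J$ be the projection of $u$ to the span
of the $\om_j$, $j\in J$. The choice of $v$ means that
\begin{equation}
x(q)\le\sqrt{-(q,q)}\quad\text{if $q$ represents a point of $P$.}
\label{height}
\end{equation}
In particular, $F_J$ lies in the ball with centre $v+u_J$ and radius
$\operatorname{artanh}|u_J|$. Thus
\begin{equation}
|u_J|^2\ge\frac{\cosh d-1}{\cosh d+1}\quad
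\text{if $F_J$ contains a segment of length $d$.} \label{seg}
\end{equation}
For an edge this says $y_i\ge\sqrt{N_i}\tanh(\ell_i/2)$. The projection
of $o$ to the span of any face represents a point of $P$. So
\eqref{height} also shows that the projection of $o$ to the span of any
elliptic subdiagram has length less than $1$.

\begin{lemma}\label{pair}
At an arbitrary vertex, let $f_i\ne f_k$, and let $\theta$ be the angle
between $\om_i$ and $\om_k$. For $S=\Sigma\setminus\{i,k\}$ write
$f_i^S=w+sv$, $f_k^S=w'+s'v$ and $\Gamma=-(f_i^S,f_k^S)$. Then
$0\le\Gamma\ne1$ and
\begin{equation}
ss'\ge(\Gamma+\cos\theta)/(1-\cos\theta). \label{ss}
\end{equation}
If $\Gamma<1$, then $S\cup\{f_i,f_k\}$ is a vertex, and its distance $d$
from $v$ satisfies
$$
\cosh^2d=\frac{|w\wedge w'|^2}{1-\Gamma^2}\ge
\frac{1+\Gamma}{1-\Gamma}\cot^2\frac\theta2 .
$$
If $\Gamma>1$, then $F_{\{i,k\}}$ contains points with
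$\cosh d=(s'+\Gamma s)/\sqrt{\Gamma^2-1}$ and
$\cosh d=(s+\Gamma s')/\sqrt{\Gamma^2-1}$. One of these numbers is at
least $2\cot(\theta/2)$.
\end{lemma}

\begin{proof}
Both $w$ and $w'$ lie in the cone spanned by $\om_i,\om_k$. Hence
$ss'-\Gamma=(w,w')\ge(1+ss')\cos\theta$, which is \eqref{ss}. If
$\Gamma=1$, then $f_i^S+f_k^S$ would be an ideal point of $P$. If
$\Gamma<1$, then
$\sinh^2d=(s^2+s'^2+2\Gamma ss')/(1-\Gamma^2)\ge2ss'/(1-\Gamma)$, and
both assertions follow. If $\Gamma>1$, take the points
$f_k^S+\Gamma f_i^S$ and $f_i^S+\Gamma f_k^S$. The square of the mean of
the two numbers is at least
$$
ss'\,\frac{\Gamma+1}{\Gamma-1}\ge
\frac{(\Gamma+1)^2}{2(\Gamma-1)}\cot^2\frac\theta2\ge4\cot^2\frac\theta2 .
\qedhere
$$
\end{proof}

Now let $i$ have exactly two neighbours $i\pm1$, joined to it by simple
edges, and let $N_i\ge3$. The components of $\Sigma\setminus i$ which
contain $i-1$ and $i+1$ are the left and right \emph{sides} of $i$. A
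side is \emph{free} if $f_i$ is not joined to it and it contains nodes
$k,l$ such that $i,k,l$ is a path with simple edges.

Suppose that $f=f_i$ is strong at $i$. For
$S=\Sigma\setminus\{i-1,i,i+1\}$, the part of $f^S$ orthogonal to $v$ is
$\kappa W$, where
$$
\kappa=g_i\sqrt{\nu(f,S)}\ne1,\qquad
W=\om_i+\alpha_-\om_{i-1}+\alpha_+\om_{i+1},\qquad \alpha_\pm\ge0 .
$$

\begin{lemma}\label{wall}
If $\kappa>1$, put $\lambda=t=\kappa^{-2}$, $\beta=\sqrt{t(1-t)}$ and
$M=\sqrt{N_i-t}$. If $\kappa<1$, assume that $i$ has a free side, and put
$\lambda=1$, $t=1.24$, $\beta=0.29$ and $M=\sqrt{N_i}$. Then
\begin{align}
(W,u)-\lambda x_i&\ge\sqrt{|W|^2-t}-\beta, \label{w1}\\
y_i-\lambda x_i&\ge\sqrt{N_i-t}-\beta+
\sum_\pm\alpha_\pm\Bigl(\frac{(\om_i,\om_{i\pm1})}M-y_{i\pm1}\Bigr).
\label{w2}
\end{align}
Under the same assumptions at an arbitrary vertex, $P$ contains a point
$q$ with $\cosh d(v,q)\ge\sqrt{N_i}+\sqrt{N_i-1}$.
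\end{lemma}

\begin{proof}
We have $x(f^S)/\kappa=\sqrt{|W|^2-\kappa^{-2}}-(W,u)$.

If $\kappa>1$, then $q=e_i+\kappa f^S$ represents a point of $P$, and
\eqref{height} for it is \eqref{w1}. Also
$\cosh^2d(v,q)\ge N_i/t+(N_i-1)/(1-t)\ge(\sqrt{N_i}+\sqrt{N_i-1})^2$.

Let $\kappa<1$. A label $6$ at $i$ would give $\wt G_2$. So either
$\kappa\ge\cos(\pi/7)$, or $\kappa=\cos(\pi/5)$ and $f^S=f$.

In the first case put $\sigma=1-\kappa^2<1/4$ and
$q=e_k+(e_i+\kappa f^S)/(2\sigma)$. This represents a point of $P$ with
$(q,q)=1-1/(4\sigma)$. Hence
$x_i+\kappa x(f^S)\le\sqrt{\sigma(1-4\sigma)}\le0.29\kappa^2$. As
$1<\kappa^{-2}<1.24$, this gives \eqref{w1}.

In the second case $\{f,i,k,l\}$ is $H_4$, and the node $f$ has
$N=54.83\ldots$ in it. Projecting $o$ to the span of this diagram, we get
\begin{equation}
x(f)/\kappa+\tfrac32x_i+x_k+\tfrac12x_l\le0.167. \label{H4}
\end{equation}
This implies \eqref{w1} because $|W|^2\ge3$. Here we take for $q$ the
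projection of $v$ to the face $H_4$. In both cases
$\cosh d(v,q)\ge\sqrt{N_i-1.53}/0.29$, which is enough.

Finally, $a=W-\om_i$ is orthogonal to $e_i$, so
$(a,\om_i)^2\le|a|^2(N_i-1)$. For $\kappa>1$ this gives
$\sqrt{|W|^2-t}\ge\sqrt{N_i-t}+(a,\om_i)/M$. For $\kappa<1$ the same
inequality follows from $|W|\ge\sqrt{N_i}+(a,\ho_i)$. This proves
\eqref{w2}.
\end{proof}

\begin{lemma}\label{cross}
Let $i$ lie in the component $C$, and let $f=f_i$.

(a) If $f_k=f$, then $k\in C$.

(b) If $C\cup f$ is elliptic, then $f$ is joined to at least two other
components, and $s^2\ge1/4$.

(c) Let $C$ have type $A$, $B$ or $D$. If $f$ is joined to only one node
$a$ of $C$, with a label $\le4$, then $C\cup f$ is elliptic and $a=i$.
\end{lemma}

\begin{proof}
(a) Each component contributes a non-negative amount to $(w,u)$. The
contribution of $C$ is at least
$(w,\ho_i)(u,\ho_i)\ge s\coth\ell_i\tanh(\ell_i/2)>s/2$. Two such
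components would contradict $(w,u)<s$.

(b) The facet $f$ has a neighbour $k$ in another component. This
component contributes some $p\ge1/4$ to $|w|^2$. By (a), the diagram
$(\Sigma\setminus k)\cup f$ is not elliptic. So $|w|^2-p\ge1$, and $f$ is
joined to a third component.

(c) A tree with labels $\le4$ contains no Lann\'er diagram, so $C\cup f$
is elliptic. If $a\ne i$, then by (b) the node $f$ has three neighbours
in $\Sigma_i$. Its component there has only simple edges. Then its
component in $\Sigma\cup f$ is a tree with labels $\le4$, which is
impossible.
\end{proof}

\subsection{Components with at most seven nodes, and $E_8$.}\label{sec:small}

\emph{One node.} If $f_i$ and $i$ are not joined by a dotted edge, Lemma
\ref{cross}(b) gives $s^2\ge1/4$ and $\nu_i\ge2$, so
$\cosh^2\ell_i\ge3/2$. Thus an exceptional $f_i$ is joined to $i$ by a
dotted edge, and it has $s^2<1/2$ and $\nu_i<3/2$. Its only other
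possible neighbour in $\Sigma$ is an isolated node. For non-exceptional
$C$, \eqref{seg} gives $\mu(C)>0.1$.

\medskip
\emph{Proof of Theorem \ref{tech}(a).} Exceptional facets of all three
kinds have $s^2<1/2$. If $f,f'$ are two of them, \eqref{gap} gives
$(f,f')=0$, so $0<(w,w')=ss'<1/2$. Therefore they are joined to a common
component. For two tails of $A_r$ the equality says
$2\cos^2(\pi/5)(r-1)=r+1$, which has no integer solution. For two facets
$f_i,f_k$ of the first kind, $(w,w')<1/2$ shows that $\{i,f_i\}$ is
orthogonal to $\{k,f_k\}$. This gives two orthogonal timelike vectors,
which is impossible.

\medskip
\emph{Two, three or four nodes.} Suppose that two adjacent nodes have
different facets $f_i$. We have $\cos\theta\ge1/2$ for $r=2$, and
$\cos\theta\ge1/\sqrt3$ for $r=3,4$. Lemma \ref{pair} and \eqref{seg}
give $\mu(C)\ge0.267$ and $\mu(C)\ge0.317$ respectively.

Otherwise all nodes of $C$ have the same facet $f$, and every Lann\'er
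subdiagram of $\Sigma\cup f$ contains $C\cup f$. Suppose that $C\cup f$
is Lann\'er. By \eqref{edge}, the edges of the simplex $F_C$ are at least
as long as those of the Lann\'er simplex. By the Appendix and
\eqref{seg}, $\mu(C)\ge0.158$, $0.234$, $0.308$ for $r=2,3,4$, except
that the triangle $(2,3,7)$ gives only $\mu(C)\ge0.09$. The longest side
of that triangle starts at $v$. If $f$ is joined to another component,
$\nu_i$ is multiplied by at least $4/3$, and again $\mu(C)\ge0.158$.

Suppose that $C\cup f$ is elliptic, so that $r\le3$. Let $a$ be the
neighbour of $f$ in $C$. For each $i\ne a$ in $C$, Lemma \ref{cross}(b)
shows that $f$ has three neighbours in $\Sigma_i$. So $\nu_i\ge4$,
$\cosh^2\ell_i\ge2$ and $\mu(C)\ge0.17$. Let $r=3$. The label $5$ of the
Lann\'er tree must disappear from the component of $f$ for both choices
of $i$. So $C=H_3$, and $a$ is its simple end. Then $s^2\ge0.4$, and
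$\nu_i\ge6$ for the other end. Hence $\mu(C)\ge0.29$.

For later use we record:
\begin{equation}
\begin{array}{l}
\mu(C)\ge0.1\ \text{for non-exceptional $C$ with $r=1$};\\
\mu(C)\ge0.158\ \text{for non-exceptional $C$ with $r=2$};\\
\mu(C)\ge0.09\ \text{for exceptional $C$ with $r=2$}.
\end{array}\label{rest}
\end{equation}

\emph{Types $B_r,D_r$ with $5\le r\le7$, and $E_6,E_7,E_8$.} Among five
nodes forming a connected diagram, two adjacent ones have different
facets. For $B_r,D_r$ take the last five nodes. For $E_7,E_8$ avoid the
end of the longest arm. We get the following bounds.
\begin{equation}
\begin{array}{c|cccccc}
 &B_5,D_5&B_6,D_6&B_7,D_7&E_6&E_7&E_8\\ \hline
\cos^2\theta\ge&1/2&2/3&5/7&5/8&3/4&7/8\\
\cot(\theta/2)\ge&2.41&3.14&3.44&2.92&3.73&5.47
\end{array}\label{cots}
\end{equation}
In each case Lemma \ref{pair} and \eqref{seg} give $\mu(C)\ge r/13$.

\medskip
\emph{Type $A_r$, $5\le r\le7$.} For any component $A_r$ put
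$y_0=y_{r+1}=0$ and $d_j=y_j-y_{j-1}$. Then
\begin{equation}
2\mu(C)=\sum_{j=1}^{r+1}d_j^2,\quad 2x_j=d_j-d_{j+1},\quad
2|u_{\{j,j+1\}}|^2=\frac{y_j^2}j+d_{j+1}^2+\frac{y_{j+1}^2}{r-j}.
\label{Aform}
\end{equation}
If $f_j\ne f_{j+1}$ for $j=1$ or $2$, Lemma \ref{pair} gives
$$
d_1^2+d_2^2+d_3^2\ge\frac{2(r-j)}{r+1}|u_{\{j,j+1\}}|^2\ge
0.41,\ 0.49,\ 0.55\quad (r=5,6,7).
$$
If this happens at both ends, then $\mu(C)\ge r/13$. So let
$f_1=f_2=f_3=f$.

If $f$ has one neighbour in $C$, its label is $\ge5$ by Lemma
\ref{cross}(c). Since $\Sigma_1$ and $\Sigma_3$ are elliptic, $f$ is a
tail. For a tail of any component, $f_4=f$ and
\begin{equation}
\cosh^2\ell_4\ge1+54.83\,(N_1\cos^2(\pi/5)-1). \label{tail}
\end{equation}
Here this gives $\mu(C)\ge0.41$, $0.46$, $0.49$, which exceeds
$(r-1)/13$.

Otherwise $f$ is joined to $1$ and to one node $b\ge3$. Ellipticity of
$\Sigma_3$ excludes a Lann\'er tree, so the cycle is Lann\'er and
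$b\le4$. Ellipticity of $\Sigma_1$ puts its multiple edge at the node
$1$. Ellipticity of $\Sigma_2$ then forces $b=3$ and label $4$. Thus
$s^2\ge1.29$, $\nu_2\ge8$ and $\mu(C)\ge0.54>7/13$.

\subsection{Components $A_r$, $r\ge8$.}

Put $J=4$ for $r\le11$, $J=6$ for $r=12$, and $J=7$ for $r\ge13$. Let
$Q=d_1^2+\dots+d_J^2$, and let $Q'$ be the same sum for the opposite
numbering. Then $\mu(C)\ge(Q+Q')/2$. Nodes of $\Sigma\setminus C$ will be
called \emph{outer}.

\begin{lemma}\label{mid}
We have $y_J\ge Y$, where $Y=1.9$, $2.038$, $2.128$ for $r=12$, $r=13$,
$r\ge14$ respectively.
\end{lemma}

\begin{proof}
Let $f=f_J$. Both sides of $J$ have at least five nodes. If $f$ is not
strong at $J$, a Lann\'er subdiagram of $\Sigma\cup f$ is therefore a
cycle. It has a label $4$ from $f$ to $J$ or to $J\pm1$. In the latter
case $f$ is also joined to $J$, so $\gamma_J>1$ and $\nu_J\ge6$, which is
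enough by \eqref{seg}. In the former case $f$ is joined to a neighbour
of $J$, since $\wt B_3$ is excluded.

If $g_J\ge1/\sqrt2$ and $f$ is joined to a neighbour of $J$, then
$\gamma_J\ge1/\sqrt2+(J-1)/(2J)$ and $\nu_J\ge2J/(J+1)$. Thus
$\cosh\ell_J\ge3.73$, $3.97$, $4.1$ respectively, and $y_J\ge Y$.

In the remaining case $f$ is strong at $J$ and is not joined to $J\pm1$.
Assume $y_J<Y$. Then $\kappa\sqrt{N_J}\le\cosh\ell_J<4.1$. If
$\kappa<1$, both sides are free and $\alpha_\pm=0$. If $\kappa>1$, then
$M<0.97\sqrt{N_J}$. Concavity of $(y_j)$ gives
$y_k\le y_JN_k/(\om_k,\om_J)$, and with our values of $Y$ this is less
than $(\om_k,\om_J)/M$ for $k=J\pm1$. So the sum in \eqref{w2} is
non-negative, and $y_J\ge\sqrt{N_J-t}-\beta\ge Y$. For $\kappa>1$ the
last step uses
$$
\sqrt{N-t}-\sqrt{t(1-t)}\ge\sqrt N-\tfrac12(\delta+\sqrt{1+\delta^2}),
\qquad \delta=\sqrt N-\sqrt{N-1}. \qedhere
$$
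\end{proof}

\begin{lemma}\label{endA}
Suppose that $f_1$ is not a tail. Then $Q\ge0.69$, $0.76$, $0.81$,
$0.85$, $0.88$ for $r=8,\dots,12$. If $n-r=2$, then $Q\ge0.919$. If
$n-r\le1$, then $Q\ge0.974$ for $r=13$, and $Q>1$ for $r\ge14$.
\end{lemma}

\begin{proof}
Put $B=(\om_2,\om_3)$ and $b(t)=\sqrt{N_3-t}-\sqrt{t(1-t)}$. Consider the
following conditions.
\begin{itemize}
\item[(1)] $y_2\ge1.33$.
\item[(2)] $y_4\ge(\om_4,\ho_3)$.
\item[(3)] $y_2-0.92x_2\ge\sqrt{N_2-1.24}-0.29$.
\item[(4)] $|u_{\{2,3\}}|^2\ge0.6$. This holds if $F_{\{2,3\}}$ has a
point with $\cosh d\ge4$.
\item[(5)] For $j=2$ or $3$, the facet $f_j=f_{j+1}$ has
$w=\om_j/\sqrt2+\om_{j+1}/2$.
\item[(6)] $y_3-tx_3\ge b(t)$ for $t=0.76$.
\item[(7)] $y_3-tx_3\ge b(t)+0.288\sqrt t\,(B/\sqrt{N_3-t}-1.33)$ for
some $t\in(0,0.76]$.
\end{itemize}
Together with Lemma \ref{mid}, they give these lower bounds for $Q$.
$$
\begin{array}{c|ccccccc}
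 &(1)&(2)&(3)&(4)&(5)&(6)&(7)\\ \hline
r=12&0.965&0.934&0.951&0.941&0.93&0.933&0.93\\
r=13&0.984&0.974&0.988&0.974&0.977&0.974&0.98\\
r\ge14&1.011&1.008&1.025&1.006&1.01&1.008&1.01
\end{array}
$$
Indeed, all conditions except (4) and (5) have the form
$\sum c_jd_j\ge h$. With $\sigma=\sum c_j$ and $z_+=\max(z,0)$, they give
$$
Q\ge\frac{h^2}{|c|^2}+\frac{(Y-h\sigma/|c|^2)_+^2}{J-\sigma^2/|c|^2}.
$$
In (6) and (7) we have $c=(1,1,1-t/2,t/2)$, and the minimum in (7) is
near $t=1/2$. In (4), formula \eqref{Aform} shows that the minimum has
$d_1=d_2=d_3$ and $y_3^2=0.6N_3$. In (5) we bound $y_j$ and $y_{j+1}$ by
\eqref{edge} and \eqref{seg}, with $\nu_j=2(r-j+1)/(r-j+2)$ and
$\nu_{j+1}=j+1$.

Without Lemma \ref{mid}, and with any $t\in(0,1)$ allowed in (6), each
of (1)--(6) gives the first assertion of the lemma. It remains to show
which conditions hold. Put $f=f_3$.

\smallskip
\emph{Case 1: $f$ is not strong at $3$.} If $f$ has one neighbour in $C$,
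then Lemma \ref{cross}(c) and ellipticity of $\Sigma_3$ show that
$w=\cos(\pi/5)\om_2$, the tail being excluded. Then $f_2=f$, and Lemma
\ref{wall} at the node $2$ gives (3).

Otherwise $C\cup f$ has a cycle, so $f$ has a multiple edge to $C$.
First let it go to a node other than $3$. Then $f$ is not joined to the
other side, so it is joined to $3$. The component of $f$ in $\Sigma_3$ is
$B_{r-2}$ (with $f$ joined to $4$), $H_3$, $F_4$ or $B_3$. By
\eqref{edge}, $\cosh\ell_3\ge2\sqrt{N_3}\ge4$, unless this component is
$B_3$ and $g_3=1/2$. In that case the label $4$ is either at the node
$2$, which is (5), or at the node $1$. In the latter case $f_2=f$,
$\nu_2=2(r-1)$ and $\cosh\ell_2>4$.

Now let the only multiple edge from $f$ to $C$ be a label $4$ at the
node $3$. Since $\wt B_3$ is excluded, $f$ is joined to $2$ or $4$. If
$f$ is joined to both sides, then $\gamma_3>1$ and $\nu_3\ge N_3\ge4$,
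so (4) holds. Let $f$ be joined to one side. An edge from $f$ to an
outer node cannot have label $3$ or $4$, because of $\wt F_4$ and
$\wt C_2$. A label $5$ gives $H_4$ in $\Sigma_3$, and (4) holds. If there
is no such edge, either we have (5), or $f_2=f$, $\nu_2=r-1$ and
$\cosh\ell_2>4$.

\smallskip
\emph{Case 2: $f$ is strong at $3$.} If $f$ is joined to both sides, then
again $\gamma_3>1$ and $\nu_3\ge N_3$, so (4) holds. Otherwise Lemma
\ref{wall} applies. We may assume that (1) and (2) fail. Then the sum in
\eqref{w2} is non-negative, and $y_3-tx_3\ge b(t)$ for some $t\in(0,1)$.
This proves the first assertion.

Let $n-r\le2$, so that $r\ge12$. If $\kappa^{-2}\ge0.76$, which includes
$\kappa<1$, we get (6). So let $t=\kappa^{-2}<0.76$. If $f$ is joined to
$1$ or $2$, then $\alpha_-\ge\sqrt{t/12}$, and \eqref{w2} gives (7).

Assume that $f$ is joined to neither. Since $f$ is strong at $3$, we have
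$f_2\ne f$. In Lemma \ref{pair} for the nodes $2,3$ we have
$$
w=p\om_2+a\om_3,\qquad w'=p'\om_3,\qquad p'^{-2}<0.76 .
$$
If $\Gamma\ge1/3$, then (4) holds, since $\sqrt2\cot(\theta/2)>4$. It
also holds if $\Gamma<1$ and $X=|w\wedge w'|^2=\frac43N_3p^2p'^2\ge16$.
So let $\Gamma<1/3$ and $X<16$. The inequality $\Gamma\ge0$ can be written
as
\begin{equation}
X\ge|w|^2+|w'|^2-1,\quad\text{with equality if }\Gamma=0. \label{X}
\end{equation}
As $|w'|^2=3X/(4p^2)$, it gives $|w|^2-1+12/p^2<16$. For $a\ge1/2$ the
left side is at least $3.38p^2+3.07p+0.15+12/p^2>16$. Hence $a<1/2$, and
$f_2$ is not joined to $3$ or $4$.

If $f_2$ is joined to $r-1$ or $r$, it is strong at $2$. For an edge to
$r-1$, or a multiple edge to $r$, we get $p\ge1.8$ and $X>16$. Since
$\Sigma_2$ is elliptic, two possibilities are left:
\begin{equation}
a=0;\qquad\text{or a simple edge to $r$, with }p\ge1.09,\ a\le0.062p.
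\label{two}
\end{equation}

Let $\Gamma=0$. By \eqref{X},
$N_3(\frac43p^2-1)=p'^{-2}(|w|^2-1)<0.76(|w|^2-1)$. This excludes the
second possibility in \eqref{two} and gives $p^2<1.077$.

We claim that $a=0$ and $p^2<1.077$ imply (3). Here
$p=(g_2+g_1/2)\sqrt{\nu_2}$, where the $g_k$ refer to $f_2$. If $f_2$ is
joined to both $1$ and $2$, the triangle has a multiple edge and
$p>1.1$. If it is joined to $1$ and not to $2$, the label is $\ge5$. A
label $5$ requires an outer neighbour, as there is no tail, and then
$p>1.3$. A label $6$ gives $\wt G_2$. A larger label gives
$p^2\ge\frac14\cot^2(\pi/7)>1.077$. So $2$ is the only neighbour of $f_2$
in $C$. If the label is $\le4$, then by Lemma \ref{cross} $f_2$ is an
inner node of $H_3$ or $H_4$ in $\Sigma_2$, and $p>1.6$. Thus $f_2$ is
strong at $2$, and Lemma \ref{wall} with $\kappa=p$ gives (3).

Finally let $0<\Gamma<1/3$. Then $f_2\perp f$, and these facets are
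joined to different nodes of one component of $\Sigma\setminus\{2,3\}$.
If this component is $\{4,\dots,r\}$, then $f$ is joined to $4$, $5$ or
$r-1$. So $p'\ge1.69$, and $X>16$ by \eqref{two}. Otherwise it is an
outer component $A_2$, so $n-r=2$ and $\Gamma\ge1/4$. For a facet which
is strong at its node and is joined to $A_2$, the coefficient $p$ or $p'$
is either less than $1$ or at least $\sqrt{3/2}$. The other kinds of
$f_2$ listed above also have $p\ge\sqrt{3/2}$ when joined to $A_2$. So
either (3) holds, or $pp'\ge3/2$ and $\cosh d\ge3.8$. In the latter case
$|u_{\{2,3\}}|^2\ge0.583$, and the computation for (4) gives
$Q\ge0.919$.
\end{proof}

\begin{lemma}\label{tailA}
If $f_1$ is a tail, then $Q\ge0.57$, $0.63$, $0.69$, $0.73$, $0.772$,
$0.8$, $0.83$ for $r=8,\dots,14$. If moreover $r=n$, then $Q>1$.
\end{lemma}

\begin{proof}
The first assertion follows from $Q\ge y_4^2/4$, \eqref{tail} and
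\eqref{seg}. Let $r=n$. Write $f_1=w_0+s_0v$ and $f_5=w+sv$. If
$\cosh\ell_5\ge7.4$, then $Q\ge y_5^2/5>1$. Otherwise
$\gamma_5\sqrt{\nu_5}<2.87$. We have $s^2=\gamma_5^2N_5-1/\nu_5$ and
$$
(w,w_0)=\gamma_5(\om_5,w_0)+\varepsilon,\qquad
\varepsilon=\tfrac25\cos(\pi/5)\sum_{k\le4}(5-k)g_k .
$$
For $r=14,15$ we have $s_0\sqrt{N_5}-(\om_5,w_0)<0.138$. Hence
$-(f_1,f_5)<0.138\gamma_5-\varepsilon<1/2$. By \eqref{gap},
$ss_0=(w,w_0)$ and $\varepsilon<0.4/\sqrt{\nu_5}$.

If $\varepsilon=0$, the equality gives $0.69<\gamma_5^2\nu_5<0.71$. This
is impossible. Indeed, if $f_5$ is joined to the node $5$ only, then
$\gamma_5^2\nu_5=g_5^2$. If it is also joined to the right side, it has a
multiple or dotted edge, and $\gamma_5^2\nu_5\ge0.9$.

If $\varepsilon>0$, the bound for $\varepsilon$ leaves only
$w=g\om_5+\om_4/2$. Here $\nu_5=5/3$ and $\gamma_5=g+2/5$. The equation
$ss_0=(w,w_0)$ gives $g=1.056\ldots$ for $r=14$ and $g=1.053\ldots$ for
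$r=15$. By \eqref{w1}, $gy_5+y_4/2\ge s-\sqrt{1-g^{-2}}>3.35$. So
$Q\ge3.35^2/(4(g+\frac12)^2+g^2)>1$.
\end{proof}

There is at most one tail. So Lemmas \ref{endA} and \ref{tailA} prove
Theorem \ref{tech}(b) for $A_r$, $8\le r\le11$.

\subsection{Components $B_r$ and $D_r$, $r\ge8$.}

Put $c(r)=\sqrt{2r-6}+\sqrt{2r-7}$.

\begin{lemma}\label{far}
Let $C$ be a component $B_r$ or $D_r$, $r\ge8$, at an arbitrary vertex,
and let $j=r-3$. Either Lemma \ref{wall} applies to the node $j$, or
$\cosh\ell_i\ge2\sqrt{2i}$ for $i=j$ or $i=j+1$.

In both cases $F_{\{j-3,\dots,r\}}$ has a point with $\cosh d\ge c(r)$
whose unit direction $\xi$ satisfies $(\xi,\ho_p)\le\sqrt{p/(j-1)}$ for
all $p\le j-3$.
\end{lemma}

\begin{proof}
Put $f=f_j$. The left side has at least four nodes, and the right side
has three. If $g_j\ge1/\sqrt2$ and $f$ is joined to both sides, then
$\gamma_j\ge0.957$ and $\nu_j\ge40/9$, so $\gamma_j\sqrt{\nu_j}\ge2$.
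This settles the case where $f$ is strong at $j$.

Let $f$ be not strong at $j$, and let $L\subset\Sigma\cup f$ be a
Lann\'er diagram. The node $j$ cannot be the only neighbour of $f$ in
$C$, since $C\cup f$ would be a non-elliptic tree with labels $\le4$. So
$f$ is joined to a side. If $L$ has a label $\ge5$, then $f$ forms $H_4$
with the right side. In this case $C=D_r$,
$s^2\ge\frac r2\cos^2(\pi/5)-1$ and $\nu_j>54$, which is enough.
Otherwise $L$ is a cycle with a label $4$, and there are three cases.

(i) This label joins $f$ to the left side. Then $L=\{j-1,j,f\}$,
$\gamma_j>1$ and $\nu_j=j$.

(ii) The facet $f$ is the short end of a diagram $B_4$ formed with the
right side of $D_r$, or it forms $F_4$ with the right side of $B_r$. Its
only other neighbour is $j$. If $g_j=1/\sqrt2$, then $\gamma_j>1$ and
$\nu_j=4$. If $g_j=1/2$, then $f_{j+1}=f$, $\gamma_{j+1}>3/4$ and
$\nu_{j+1}=2(j+1)$.

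(iii) This label joins $f$ to $j$. Then $f$ is joined to the right side,
as otherwise $\{f,j,\dots,r\}$ is parabolic. We may assume that it is not
joined to the left side. Since $\wt B_3$ and $\wt F_4$ are excluded,
$w=\om_j/\sqrt2+\om_{j+1}/2$. So $f_{j+1}=f$, $\gamma_{j+1}>1$ and
$\nu_{j+1}=j+1$.

This proves the first assertion. For the second, take $v_i$ or the point
$q$ of Lemma \ref{wall}. If $\xi$ lies in the span of
$\om_{j-1},\dots,\om_r$, the bound is clear. Otherwise $\kappa<1$ and the
left side was used. With $\tau=\kappa^{-2}$, the direction $\xi$ is then
that of $\alpha_+\om_{j+1}$ plus one of the vectors
$$
\tfrac34\om_{j+1}+\tfrac14\om_{j-3},\qquad
\tfrac\tau2\om_{j+1}+(2-\tfrac{3\tau}2)\om_{j-1}+(\tau-1)\om_{j-2}.
$$
Both are convex combinations with squared length at least $2(j-1)$, and
the bound follows.
\end{proof}

\begin{lemma}\label{path}
Let $C$ be a component $B_r$ or $D_r$ at an arbitrary vertex $v$. Then
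$F_C$ has a point $q$ with $\cosh d(v,q)\ge R(r)$, where
$$
\begin{array}{c|cccccc}
r&6&7&8&9&10&\ge11\\ \hline
R(r)&3.14&3.44&6.16&6.78&12.7&14
\end{array}
$$
\end{lemma}

\begin{proof}
For $r\le9$ use \eqref{cots} and Lemma \ref{far}. For $r\ge10$ we use two
kinds of broken lines.

\emph{A right turn.} Suppose that a vertex $v'\in F_{\{1,\dots,k\}}$ has
$\{k+1,\dots,r\}$ as a component. The span of this component is
orthogonal to the segment $v'v$. By induction we get $q$ with
$\cosh d(v,q)\ge\cosh d(v,v')\,R(r-k)$.

\emph{An oblique turn.} Suppose that $i\le2$ and $f_i$ is joined to $i+1$.
Then $f_i$ has some number $p$ in a component of $\Sigma_i$ of type $B$
or $D$ with $r'=r-i+p$ nodes, and $\nu_i=2p$. Lemma \ref{far} at $v_i$
and the law of cosines give $q\in F_C$ with
$$
\cosh d(v,q)\ge\cosh\ell_i\cdot c(r')\bigl(1-\sqrt{p/(r'-4)}\bigr).
$$
If $\cosh\ell_i\ge3.41\sqrt p$, this is at least $R(r)$. The least value
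occurs for $i=2$, $p=1$.

For $i\le2$, the only possible neighbour of $f_i$ in $\{i+1,\dots,r\}$ is
$i+1$. If $f_2$ is joined to $3$, then $\Sigma\cup f_2$ contains a
Lann\'er diagram only if $g_2\ge1/\sqrt2$. So
$\cosh\ell_2\ge3.41\sqrt p$, and we make an oblique turn. Assume that
$f_2$ is not joined to $3$. If $\cosh\ell_2\ge2.07$, we make a right turn
at $v_2$. So let $\cosh\ell_2<2.07$.

Let $f_1\ne f_2$, and apply Lemma \ref{pair}. If $\Gamma<1$, we make a
right turn at the vertex given there, which has $\cosh d\ge2.41$. If
$\Gamma>1$, then \eqref{ss} gives $s>3.21$. If $f_1$ is not joined to
$2$, we make a right turn at $v_1$. If it is joined to $2$, then
$p\le6$ and $\sinh\ell_1=s\sqrt{p+1}\ge3.41\sqrt p$, and we make an
oblique turn.

Let $f_1=f_2=f$. By \eqref{edge}, the bound for $\ell_2$ excludes an edge
from $f$ to $2$ and a label $\ge7$ at the node $1$. Labels $4$ and $6$ at
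the node $1$ give parabolic subdiagrams. If the label is $5$, the bound
shows that $f$ is a tail. Then $\cosh\ell_4\ge4.23$, and we make a right
turn at $v_4$. If the label is $3$, the component of $f$ in $\Sigma_2$
has a label $5$, and $\nu_2<18$. So $f$ is the middle node of $H_3$. Then
$f_3=f$ and $\cosh\ell_3\ge3.7$, and we make a right turn at $v_3$.
\end{proof}

We return to the farthest vertex. Put $\mu^\circ=\mu(C)-x_1^2$, which is
$|u_{\{2,\dots,r\}}|^2$. Put $m_r=r/13$ for $10\le r\le12$, and $m_r=1$
for $r\ge14$. Put $m_{13}=12/13$ if $C$ has a tail, and $m_{13}=0.984$
otherwise.

\begin{lemma}\label{endB}
Let $r\ge10$ and $\mu^\circ\le m_r$. Then $|u_{\{2,3\}}|\ge0.858$, or
$|u_{\{2,3,4\}}|\ge0.907$, or the projection of $u$ to $3\om_1+\om_5$
has length at least $0.888$.
\end{lemma}

\begin{proof}
Let $k=3$ or $4$, and put $z=|u_{\{2,\dots,k\}}|$. Suppose that a vertex
$v'\in F_{\{2,\dots,k\}}$ at distance $d$ from $v$ has
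$\{k+1,\dots,r\}$ as a component. The projection of $o$ to the span of
this component has length at most $\sqrt{m_r-z^2}$. Apply \eqref{height}
to the point which Lemma \ref{path} gives at $v'$. We get
\begin{equation}
\cosh d-z\sinh d\le x(v')\le1/R(r-k)+\sqrt{m_r-z^2}. \label{leg}
\end{equation}
This has the following consequences.

(i) If $k=3$ and $\cosh d\ge3.146$, then $z\ge0.858$.

(ii) If $k=4$, and either $\cosh d\ge5.8$, or $C$ has a tail and
$\cosh d\ge4.236$, then $z\ge0.907$.

In both, the closest case is $r=14$. At the stated values of $z$, the
outer terms of \eqref{leg} are then $0.586\ldots>0.585\ldots$ and
$0.502\ldots>0.499\ldots$ respectively. Note also that a point of
$F_{\{2,3\}}$ with $\cosh d\ge6.6$ is enough by itself, by \eqref{seg}.

Put $f=f_3$. It can be joined to a node $k>4$ only by forming $E_8$ with
the right side of $D_{10}$. Then $g_3\ge1/\sqrt2$ and $\nu_3=8$, so
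$\cosh\ell_3>6.6$. Two cases are left.

\smallskip
\emph{Case 1: $f$ is not joined to the right side.} Let $f$ be strong at
$3$. Then $f_2\ne f$, and $f_2$ is not joined to $\{4,\dots,r\}$. Apply
Lemma \ref{pair}, where $\cot(\theta/2)=\sqrt2+\sqrt3$. If $\Gamma<1$,
use (i). If $\Gamma>1$ and $s'\ge2.99$, use (i) at $v_3$. If $\Gamma>1$
and $s'<2.99$, then by \eqref{ss} the face $F_{\{2,3\}}$ has a point with
$$
\cosh d\ge\frac{2.99+1.82\,\Gamma(\Gamma+0.8)}{\sqrt{\Gamma^2-1}}>6.6 .
$$

Let $f$ be not strong at $3$. If it has one neighbour in $C$, then by
Lemma \ref{cross}(c) either it is a tail, or $w=\cos(\pi/5)\om_2$. For a
tail, use (ii) at $v_4$. In the other case \eqref{H4} gives
$(3y_1+y_5)/4\ge1.405$, which is the third alternative.

If $f$ has two neighbours in $C$, they are $3$ and one of $1,2$. A label
$4$ at the node $3$ or $1$ gives a parabolic subdiagram. So there is a
multiple edge at $2$, or a label $5$ at $1$. Then $\cosh\ell_3>4$, and we
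use (i).

\smallskip
\emph{Case 2: $f$ is joined to $4$.} Then $g=g_3\ge1/\sqrt2$. If $f$ is
joined to the left side, then $\nu_3\ge6$ and $\cosh\ell_3>8$. Assume
that the left side is free. If $g=1/\sqrt2$, then $f$ has no outer
neighbour, because of $\wt F_4$. So $f_4=f$ and $\cosh\ell_4>5.8$, and we
use (ii).

Let $f$ be strong at $3$. In Lemma \ref{wall}, $W=\om_3+\om_4/(2g)$. The
left side of \eqref{w1} is $(W+\lambda e_3,u)$, and $W+\lambda e_3$ lies
in the span of $\om_2,\om_3,\om_4$. For $\kappa\le1.07$, the right side
divided by $|W+\lambda e_3|$ exceeds $0.907$.

Let $\kappa>1.07$. If $f$ has an outer neighbour, \eqref{edge} gives
$\cosh\ell_3>6.9$. Otherwise $g=\kappa$, $\cosh\ell_3\ge5.43$, and $f$ is
the first node of the component $\{f,4,\dots,r\}$ of $\Sigma_3$. Put
$z=(u,\ho_3)$ and $\chi=1/\sqrt{r-6}$, and assume $z\le0.858$. At $v_3$,
the coordinate of $o$ in the direction of $v$ is
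$\sinh\ell_3-z\cosh\ell_3$. Lemma \ref{far} at $v_3$ and \eqref{height}
give
$$
\cosh\ell_3-z\sinh\ell_3\le\frac1{c(r-2)}
+\chi(\sinh\ell_3-z\cosh\ell_3)+\sqrt{(1-\chi^2)(m_r-z^2)} .
$$
This is false for $\cosh\ell_3\ge5.43$ and $z\le0.858$. The closest case
is $r=13$, where the two sides are $0.850\ldots$ and $0.844\ldots$ .
\end{proof}

\begin{lemma}\label{massB}
We have $\mu(C)\ge0.7$ for $r=8,9$. For $r\ge10$ we have $\mu(C)>m_r$.
If $r=13$, $C$ has no tail and $\mu(C)<1$, then $\mu^\circ>0.984$ and
$y_2<1.63$.
\end{lemma}

\begin{proof}
Let $j=r-3$. Lemma \ref{far} and \eqref{w2} give a convex combination $Z$
of $\om_{j-1},\om_j,\om_{j+1}$ with $(u,Z)\ge h$ and $|Z|^2=2K$, where
$(h,K)$ is one of the pairs
$$
(\sqrt{2j-t}-\beta,\ j-\lambda+\lambda^2/2),\qquad
(\sqrt{2i}-1/2,\ i)\ \text{ for } i=j,\,j+1,
$$
$$
(\sqrt{2j}\,(1-1/j),\ j-1),\qquad(\sqrt{2j},\ j+1).
$$
The last two pairs cover the case where a term of the sum in \eqref{w2}
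is negative. For $r=8,9$ we get $\mu(C)\ge h^2/(2K)\ge0.7$.

Let $V$ be a subspace to which $Z$ has projection of length $\sqrt{2k}$,
and $u$ has projection of length at least $a\ge0.8$. Then the squared
projection of $u$ to $V+\mathbb RZ$ is at least
\begin{equation}
a^2+\frac{(h-a\sqrt{2k})^2}{2(K-k)}. \label{comb}
\end{equation}
The three alternatives of Lemma \ref{endB} give $(a,k)=(0.858,3)$,
$(0.907,4)$ and $(0.888,3.2)$. The minimum of \eqref{comb} occurs for the
first pair $(h,K)$ with $t$ near $0.52$. It exceeds $0.89$, $0.92$,
$0.95$, $0.984$, $1.006$ for $r=10,11,12,13$ and $r\ge14$ respectively.
This proves $\mu(C)>m_r$.

In the first two alternatives \eqref{comb} is a bound for $\mu^\circ$.
For $r=13$ it exceeds $1$ in the third alternative. It also exceeds $1$
for $(a,k)=(0.815,2)$, which is the case $y_2\ge1.63$. This proves the
last assertion.
\end{proof}

This completes the proof of Theorem \ref{tech}(b).

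\subsection{Components with at least twelve nodes.}

We prove Theorem \ref{tech}(c) by contradicting \eqref{budget}. We use
\eqref{rest} and parts (a) and (b) for the other components.

If $n-r=3$, then $r=12$. Without a tail, the sum in \eqref{budget} is at
least $0.88+2/13>1$. With a tail it is at least
$(0.772+0.88)/2+3/13>1$.

If $n-r=2$, the sum is at least $0.919+0.09>1$ without a tail. With a
tail it is at least $(0.772+0.919)/2+0.158>1$.

Let $r\ge14$. Then $\mu(C)>1$, unless $n=15$ and $C=A_{14}$ has a tail.
In that case the sum is at least $(0.83+1)/2+0.1>1$.

It remains to consider $n=14$ and $r=13$. Let $C_0$ be the isolated node,
and let $f_0=w_0+s_0v$ be its facet. By Lemma \ref{cross}(b), they are
joined by a dotted edge.

Suppose that $C=A_{13}$ has a tail, whose $s$ is less than $1/2$. If
$f_0$ is joined to $C$, its $\nu$ is at least $13/7$. Otherwise $s_0>1$
by \eqref{gap}. In both cases $\mu(C_0)\ge0.15$, and the sum is at least
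$(0.8+0.974)/2+0.15>1$. In all other cases $\mu(C)\ge12/13$, so we may
assume that $C_0$ is exceptional.

Now $C$ has no tail, and $f_0$ is not joined to $C$. For the facet
$f_1=w_1+s_1v$, the product $(w_0,w_1)$ is $0$ or at least $1/2$. By
\eqref{gap}, $s_0s_1\ge1/2$ in either case. With
$T(s)=s/(1+\sqrt{1+s^2})$, formulas \eqref{edge} and \eqref{seg} give
$$
\mu(C_0)\ge T(s_0)^2,\qquad y_1\ge\sqrt{N_1}\,T(1/(2s_0)).
$$

Let $C$ be $B_{13}$ or $D_{13}$. By Lemma \ref{massB},
$x_1=y_1-y_2/2\ge y_1-0.815$. The sum in \eqref{budget} is at least
$$
0.984+T(s_0)^2+\bigl(\sqrt2\,T(1/(2s_0))-0.815\bigr)_+^2\ge0.984+0.018>1 .
$$
The minimum is near $s_0=0.26$.

Let $C=A_{13}$. It is enough to show that $Q+\mu(C_0)\ge1$ for each of
the two numberings. Suppose that condition (1) or (3) in the proof of
Lemma \ref{endA} holds. Then $Q\ge0.984$, which is enough if
$T(s_0)^2\ge0.016$. Otherwise $d_1=y_1\ge0.83$. Adding this constraint to
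(1) or (3) and Lemma \ref{mid} raises the bound for $Q$ above $1$.

If neither (1) nor (3) holds, then $y_2<1.33$ and one of the other five
conditions holds. The bounds obtained from them do not involve $y_1$.
Since $d_1^2+d_2^2=y_2^2/2+2x_1^2$, we may add $2x_1^2$ to these bounds.
Thus
$$
Q+\mu(C_0)\ge0.974+T(s_0)^2+2\bigl(1.362\,T(1/(2s_0))-0.665\bigr)_+^2
\ge0.974+0.03>1 .
$$
The minimum is near $s_0=0.36$. Theorem \ref{tech} is proved.

\section{Appendix: Numerical data for elliptic and Lann\'er diagrams}

All numbers below come from inverting Gram matrices of unit normals.

For $A_r$, numbered along the path,
$(\om_i,\om_k)=2i(r+1-k)/(r+1)$ for $i\le k$. In particular, a node joined
by simple edges to the ends of $A_a$ and $A_b$ has
$\nu=2(a+1)(b+1)/(a+b+2)$.

For $B_r$, the label $4$ joins $r-1$ and $r$. We have $(\om_i,\om_k)=2i$
for $i\le k\le r-1$, $(\om_i,\om_r)=\sqrt2\,i$ for $i<r$, and $N_r=r$.

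For $D_r$, the nodes $r-1$ and $r$ are joined to $r-2$. We have
$(\om_i,\om_k)=2i$ for $i\le k\le r-2$. For $i\le r-2$ we have
$(\om_i,\om_{r-1})=(\om_i,\om_r)=i$. Also $N_{r-1}=N_r=r/2$.

For the other diagrams with a multiple edge, the numbers $N_i$ along the
path, starting at the label $5$ when there is one, are as follows.
$$
\begin{array}{c|l}
I_2(m)&1/\sin^2(\pi/m),\ \ 1/\sin^2(\pi/m)\\
F_4&4,\ \ 12,\ \ 12,\ \ 4\\
H_3&7.85\ldots,\ \ 10.47\ldots,\ \ 3.618\ldots\\
H_4&54.83\ldots,\ \ 82.24\ldots,\ \ 37.88\ldots,\ \ 10.47\ldots
\end{array}
$$

The longest side of the triangle $(2,3,7)$ has
$\cosh\ell=\cot(\pi/3)\cot(\pi/7)=1.1988\ldots$ . The triangles
$(2,4,5)$, $(2,3,8)$ and $(3,3,4)$ each have a side with
$\cosh\ell\ge1.376$. Sides grow as angles decrease, so the same holds for
every other Lann\'er triangle.

A Lann\'er diagram with four nodes contains $H_3$ or $B_3$ with
$s^2\ge0.8$ for the remaining node, and some edge at this vertex has
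$\nu_i\ge2$. So its simplex has an edge with $\cosh^2\ell\ge2.6$. A
Lann\'er diagram with five nodes contains $H_4$ or $F_4$ with
$s^2\ge1.618$ and some $\nu_i\ge8/5$. So its simplex has an edge with
$\cosh^2\ell\ge3.588$.

\end{document}
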